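\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\LL}{\mathcal{L}}

\title{On the classification of groups of type $E_6$ and $E_8$\\ by cohomological invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k_0$ be a field of characteristic $0$. We show that cohomological invariants do not classify the groups of type $E_8$, or those of inner type $E_6$, over extensions of $k_0$. For each of the two types we construct infinitely many groups on which all cohomological invariants agree, and no two of which become isomorphic over an extension of degree prime to $3$. In particular the Rost invariant of $E_8$ is not injective at the prime $3$, although its kernel there is known to be trivial. In type $E_6$, the groups are twists of one another by simply connected torsors with zero Rost invariant. The proof turns the isomorphism problem into an equation in norms from three cubic fields, which is obstructed by a reciprocity law.
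\end{abstract}

\section{Introduction}

Let $G$ be a linear algebraic group over a field $k_0$. A \textit{cohomological invariant} of $G$ is a morphism of functors $\HH^1(-,G)\to \HH^i(-,M)$ on field extensions of $k_0$, where $M$ is a discrete torsion Galois module over $k_0$. Serre asked whether the three known invariants of the split group of type $F_4$ classify its torsors (\cite{Se}, \S 9.4). The problem makes sense for each exceptional type. We state it in a weak form, which allows every invariant and looks at one prime at a time.

\begin{question}\label{question}
Let $G$ be a split adjoint simple $k_0$-group of exceptional type, $F/k_0$ a field extension and $p$ a prime. Suppose that every cohomological invariant of $G$ takes the same value on $\xi,\xi'\in\HH^1(F,G)$. Do the twisted groups ${}_{\xi}G$ and ${}_{\xi'}G$ become isomorphic over a finite extension of $F$ of degree prime to $p$?
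\end{question}

For $G_2$ the answer is positive, because an octonion algebra is determined by the symbol of its norm form (\cite{Se}, \S 8). Rost (\cite{Ro1}) gave a positive answer for $F_4$. For the larger groups, the known results mostly compare a torsor with the trivial one. The Rost invariant has trivial kernel for quasi-split simply connected groups of type $E_6$ and $E_7$ (\cite{Ga}). Chernousov proved the same for split $E_8$, up to extensions of degree prime to $p$, when $p=5$ (\cite{Ch1}) and when $p=3$ (\cite{Ch2}). Invariants also detect isotropy in many cases (\cite{GPS}, \cite{GHZ}), and they classify certain isotropic groups of outer type $E_6$ (\cite{GP}). At the prime $2$, the Rost invariant does not separate the compact real form of $E_8$ from the split one, but the Stiefel--Whitney classes of the Killing form do. To our knowledge, Question \ref{question} has been open for $E_6$ and $E_8$. In this paper we answer it in the negative for both.

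\begin{theorem}\label{mainthm}
Let $k_0$ be a field of characteristic $0$ and let $G$ be the split adjoint $k_0$-group of type $E_6$ or $E_8$. There are a field $F/k_0$ and an infinite subset of $\HH^1(F,G)$ on which every cohomological invariant of $G$ is constant, and such that the corresponding forms of $G$ are pairwise non-isomorphic over every finite extension of $F$ of degree prime to $3$.
\end{theorem}

The torsors are explicit. When $k_0=\QQ$, a pair with these properties already exists over $\QQ(\sqrt{-3})(x,t_1,t_2)$ in type $E_6$, and over $\QQ(\sqrt{-3})(x,t_1,t_2,t_3)$ in type $E_8$.

Two groups of inner type $E_6$ with the same Tits class can be compared in a further way. One is a twist of the other by a torsor under the simply connected cover, and this torsor has a Rost invariant. This is not an invariant of the split adjoint group, so Theorem \ref{mainthm} does not cover it. We show that it does not help either.

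\begin{theorem}\label{rostthm}
Let $k_0$ be a field of characteristic $0$. There are a field $F/k_0$, a simply connected $F$-group $\tilde{G}_1$ of inner type $E_6$ and infinitely many classes in $\HH^1(F,\tilde{G}_1)$ with zero Rost invariant, such that the corresponding twists of $\tilde{G}_1$ are pairwise non-isomorphic over every finite extension of $F$ of degree prime to $3$.
\end{theorem}

Our torsors are induced from an elementary abelian $3$-subgroup of $G$. Such subgroups were studied by Griess (\cite{Gr}). The torsors are anisotropic loop torsors in the sense of Gille and Pianzola (\cite{GiPi}), and Lemma \ref{loop} is a variant of their rigidity theorem for these. We prove it directly, since we need it after a finite extension. The obstruction in Lemma \ref{multinorm} is a function field form of the Brauer--Manin obstruction for multinorm equations (\cite{CT}, \cite{BLP}). The examples rest on a relation between two symbols of degree $3$, in the spirit of Tignol's counterexample to the common slot lemma in odd degree (\cite{Ro2}, Appendix).

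Section \ref{prelim} contains three lemmata which do not involve exceptional groups. In Section \ref{construction} we construct the torsors. We show in Section \ref{noniso} that they give non-isomorphic groups, and in Section \ref{invariants} that they have the same invariants. The last section treats the Rost invariant in type $E_6$.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

From now on $k$ is a field of characteristic $0$ containing a primitive cube root of unity $\omega$, which we use to identify $\mu_3$ with $\FF_3$. For a field $E\supseteq k$ and $a\in E^*$, the character $\chi_a:\Gal(\overline{E}/E)\to\FF_3$ is defined by $\sigma(\sqrt[3]{a})=\omega^{\chi_a(\sigma)}\sqrt[3]{a}$. We write $(a,b)$ for $\chi_a\cup\chi_b$. Put $K=k(x)$ and
\[
a_1=x,\qquad a_2=1-x,\qquad a_3=\frac{x}{1-x},\qquad a_4=x(1-x).
\]
For a field $E\supseteq K$, let $N_i(E)\subseteq E^*$ be the group of norms of units of the \'etale algebra $E[y]/(y^3-a_i)$. It contains $a_i$ and $E^{*3}$. It is all of $E^*$ if $a_i$ is a cube in $E$.

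\subsection{Lemmata}

If $P$ is a closed point of the affine line over a field $E\supseteq k$, we identify the completion of $E(x)$ at $P$ with $E(P)((\varpi))$ as an $E$-algebra.

\begin{lemma}\label{faddeev}
Let $G$ be a linear algebraic $k$-group, $E/k$ a field extension and $\xi,\xi'\in\HH^1(E(x),G)$. Suppose that over the completion at each closed point $P$ of $\mathbb{A}^1_E$, either
\begin{itemize}
\item[(i)] $\xi$ and $\xi'$ are equal, or
\item[(ii)] $\xi$ and $\xi'$ both come from $\HH^1(E(P),G)$.
\end{itemize}
Suppose also that (i) holds at $x=0$. Then every cohomological invariant of $G$ takes the same value on $\xi$ and $\xi'$.
\end{lemma}

\begin{proof}
Let $I$ be an invariant with values in $\HH^i(-,M)$ and put $u=I(\xi)-I(\xi')$. In either case, the image of $u$ over $E(P)((\varpi))$ comes from $\HH^i(E(P),M)$. So $u$ has zero residue at every $P$. By the Faddeev exact sequence, $u$ comes from $\HH^i(E,M)$ (\cite{GMS}, Part I, \S 9). The map $\HH^i(E,M)\to\HH^i(E((x)),M)$ is injective (\cite{GMS}, Part I, \S 7) and kills $u$. Hence $u=0$. The two cited facts pass from finite to torsion modules by direct limits.
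\end{proof}

\begin{lemma}\label{multinorm}
Let $\mu\in k^*$ and let $K'/K$ be a finite extension of degree prime to $3$. If $\mu\in N_1(K')N_2(K')N_3(K')$, then $\mu\in k^{*3}$.
\end{lemma}

\begin{proof}
The norm from $K'$ to $K$ maps $N_i(K')$ into $N_i(K)$. So $\mu^{[K':K]}$ lies in the group $N_1(K)N_2(K)N_3(K)$. This group contains all cubes, so we can write $\mu=n_1n_2n_3$ with $n_i\in N_i(K)$. Note that $(a_i,n_i)=0$.

For a closed point $v$ of $\mathbb{P}^1_k$, let $K_v$ be the completion and $k(v)$ the residue field. The residue $\partial_v(a,h)\in k(v)^*/k(v)^{*3}$ of a symbol is the class of $a^{v(h)}h^{-v(a)}$. It depends only on the image of the symbol over $K_v$. Weil's reciprocity law (\cite{GS}, \S 7.4) says that $\prod_v N_{k(v)/k}\,\partial_v(a,h)=1$.

Let $S$ be the set of those $v$ for which $a_1$ is a cube in $K_v$. Then $1\in S$ and $0,\infty\notin S$. Define a homomorphism
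\[
\Theta:K^*\to k^*/k^{*3},\qquad \Theta(h)=\prod_{v\in S}N_{k(v)/k}\,\partial_v(a_2,h).
\]
Clearly $\Theta(n_2)=1$. For $v\in S$ we have $(a_2,n_3)=-(a_3,n_3)=0$ over $K_v$, because $a_2a_3=a_1$. Hence $\Theta(n_3)=1$.

We claim that $\partial_v(a_2,n_1)=1$ for all $v\notin S$. At $v=0$, the element $a_2$ is a cube in $K_v$. At $v=\infty$, the element $a_1/a_2$ is a cube in $K_v$, so that $(a_2,n_1)=(a_1,n_1)=0$ over $K_v$. At any other $v\notin S$, both $a_1$ and $a_2$ are units and $K_v(\sqrt[3]{a_1})$ is an unramified cubic field extension. Thus $3$ divides $v(n_1)$ and the residue is trivial. This proves the claim, and the reciprocity law now gives $\Theta(n_1)=1$.

Therefore $\Theta(\mu)=1$. On the other hand, $(a_2,\mu)$ has trivial residue away from $1$ and $\infty$, and only the first of these points is in $S$. So $\Theta(\mu)$ is the class of $\mu^{-1}$.
\end{proof}

\subsection{Loop algebras}

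Let $F=K(t_1,\ldots,t_r)$ be a rational function field. Fix cube roots of the $t_j$ in $\overline{F}$ and write $t^{m/3}=\prod_j (\sqrt[3]{t_j})^{m_j}$ for $m\in\ZZ^r$. Let $\g=\bigoplus\g_m$ be a finite dimensional Lie algebra over $K$, graded by $(\ZZ/3)^r$. Its \textit{loop algebra} is the Lie algebra over $F$
\[
\LL(\g)=\bigoplus_{m\in\{0,1,2\}^r}\g_m\otimes_K F\,t^{m/3}\ \subseteq\ \g\otimes_K\overline{F}.
\]
It is an $F$-form of $\g\otimes_K\overline{F}$. We say that $\g$ satisfies $(\ast)$ if, for every finite extension $K'/K$ of degree prime to $3$, no non-zero homogeneous element of $\g\otimes_K K'$ is $\ad$-nilpotent.

\begin{lemma}\label{loop}
Let $\g$ and $\g'$ satisfy $(\ast)$. Suppose that $\LL(\g)$ and $\LL(\g')$ become isomorphic over a finite extension $F'/F$ of degree prime to $3$. Then $\g$ and $\g'$ become isomorphic, as graded Lie algebras, over a finite extension $K'/K$ of degree prime to $3$.
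\end{lemma}

\begin{proof}
Let $v$ be the valuation of $F$ which is trivial on $K$ and sends $t_1,\ldots,t_r$ to the standard basis of $\ZZ^r$, ordered lexicographically. Its residue field $K$ has characteristic $0$. Hence $[F':F]$ is the sum, over the extensions of $v$ to $F'$, of the products of ramification index and residue degree (\cite{EP}, \S 3.3). Choose an extension for which both numbers are prime to $3$. Let $\Delta$ be its value group and $K'$ its residue field. Extend it further to $\overline{F}$ and call it $v$ again. Since $\Delta/\ZZ^r$ has order prime to $3$, the elements $v(t^{m/3})=m/3$ with $m\in\{0,1,2\}^r$ are pairwise incongruent modulo $\Delta$.

For $X\in\g\otimes_K\overline{F}$, let $w(X)$ be the least valuation of a coordinate of $X$ in a homogeneous $K$-basis of $\g$. Let $X$ be a non-zero element of $\LL(\g)\otimes_F F'=\bigoplus\g_m\otimes_K F't^{m/3}$. The values of $w$ on its non-zero components are distinct modulo $\Delta$, so the minimum is attained at exactly one index $m$. Choose $c\in F't^{m/3}$ with $v(c)=w(X)$. Then $c^{-1}X$ has integral coordinates, and its reduction $\overline{X}$ is a non-zero element of $\g_m\otimes_K K'$. The matrix of $\ad(c^{-1}X)$ is integral, and its reduction $\ad\overline{X}$ is not nilpotent by $(\ast)$. So its eigenvalues are integral and one of them is a unit. We conclude that
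\[
w(X)=\min\{v(\lambda)\ :\ \lambda\in\overline{F} \text{ is an eigenvalue of } \ad X\}.
\]
The same formula holds for $\g'$. Hence any isomorphism $\varphi:\LL(\g)\otimes_F F'\to\LL(\g')\otimes_F F'$ preserves $w$.

Let $m\in\ZZ^r$. The map which sends $X$ to the reduction of $t^{-m/3}X$ identifies
\[
\{X\in\LL(\g)\otimes_F F' : w(X)\geq m/3\}\ \big/\ \{X\in\LL(\g)\otimes_F F' : w(X)>m/3\}
\]
with $\g_m\otimes_K K'$, where the index is read modulo $3$. So $\varphi$ induces $K'$-linear isomorphisms $\varphi_m:\g_m\otimes_K K'\to\g'_m\otimes_K K'$. They depend only on $m$ modulo $3$, because $\varphi$ commutes with multiplication by the $t_j$. They satisfy $\varphi_{m+m'}[Y,Y']=[\varphi_mY,\varphi_{m'}Y']$, because both $\varphi$ and reduction preserve brackets. Their sum is the required isomorphism.
\end{proof}

\section{Construction of the torsors}\label{construction}

Let $G$ be the split adjoint $k$-group of type $E_6$ or $E_8$. Put $n=3$ in the first case, $n=4$ in the second, and $r=n-1$. Let $\s=\Lie(G)$, let $T$ be a split maximal torus and let $\Phi$ be the root system. The character group of $T$ is the root lattice $Q$. We give the roots squared length $2$.

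\subsection{The subgroup of type $nA_2$}

By Borel--de Siebenthal theory, $\Phi$ contains a closed subsystem $\Psi=\Psi_1\sqcup\dots\sqcup\Psi_n$ of full rank with each $\Psi_i$ of type $A_2$. It gives a homomorphism
\[
\iota:\SL_3^{\,n}\to G
\]
with central kernel $C\subseteq\mu_3^n=\FF_3^n$, which maps the diagonal torus $\tilde{T}$ onto $T$. Let $Q'$ and $P'$ be the root and weight lattices of $\Psi$. Then $P'/Q'=\FF_3^n$ is the character group of $\mu_3^n$, and $C$ is the orthogonal complement of the subspace $D=Q/Q'$.

The lattice $Q'$ has discriminant $3^n$, while $Q$ has discriminant $3$ or $1$. So $\dim D=n-2$ and $\dim C=2$. If the class of a vector of $P'$ has $j$ non-zero coordinates, then its squared length lies in $2j/3+2\ZZ$. As $Q$ is even, every non-zero element of $D$ has exactly three non-zero coordinates. This has two consequences.

First, no coordinate vanishes identically on $D$. For $n=3$ this is clear. For $n=4$, a plane inside a coordinate hyperplane would contain a non-zero vector with two zero coordinates.

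Second, any two coordinates are linearly independent on $C$, since a relation between them is an element of $D$. Composing $\iota$ with the inverse transpose on one factor changes the sign of one coordinate. We may therefore assume that
\begin{equation}\label{code}
C=\{(c_1,\,c_2,\,c_1-c_2,\,c_1+c_2)\ :\ c_1,c_2\in\FF_3\}.
\end{equation}
\textit{Here and below, the fourth coordinate and all conditions on it are to be omitted when $n=3$.}

\subsection{An elementary abelian subgroup}

The group $Z=\iota(\mu_3^n)\subseteq T(k)$ has character group $D$. Put
\[
z_1=\iota(\omega,1,1,1),\qquad z_2=\iota(1,\omega,1,1).
\]
By (\ref{code}), these form a basis of $Z$ when $n=4$. When $n=3$, the element $z_1$ generates $Z$ and $z_2=z_1^{-1}$.

Let $\delta=\mathrm{diag}(1,\omega,\omega^2)$ and let $\pi\in\SL_3(k)$ be the cyclic permutation matrix with $\pi\delta\pi^{-1}=\omega\delta$. Put $d=\iota(\delta,\ldots,\delta)$. For $c\in\FF_3^n$, put $\gamma(c)=\iota(\pi^{c_1},\ldots,\pi^{c_n})$. Then
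\begin{equation}\label{commutator}
\gamma(c)\,d\,\gamma(c)^{-1}=\iota(\omega^{c_1},\ldots,\omega^{c_n})\,d.
\end{equation}
Thus the groups
\[
A=Z\times\langle d\rangle\cong(\ZZ/3)^r,\qquad \Gamma=\gamma(C)\cong(\ZZ/3)^2
\]
commute, and $A\times\Gamma$ is an abelian subgroup of $G(k)$. The element $\gamma(c)$ normalizes $T$. It acts on the plane spanned by $\Psi_i$ as the $c_i$-th power of a rotation of order $3$.

\begin{lemma}\label{centralizer}
\
\begin{itemize}
\item[(a)] The fixed subalgebra of $A$ in $\s$ is $\Lie(T)$.
\item[(b)] No non-trivial cocharacter of $T$ is fixed by $\Gamma$.
\item[(c)] Let $\Omega\supseteq k$ be algebraically closed and let $h\in\Aut(\s\otimes_k\Omega)$ commute with $A$. Then $h$ normalizes $T$. If moreover its image in $\Aut(\Phi)$ commutes with that of $\Gamma$, then $h\in\Gamma\cdot T(\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
A root which is trivial on $Z$ lies in $Q'$, hence in $\Psi$. No root of $\Psi$ is trivial on $d$. This proves (a). Part (b) holds because no coordinate vanishes on $C$.

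In (c), $h$ normalizes $T$ by (a). Let $w$ be its image in $\Aut(\Phi)$. Since $w$ fixes $Z$ pointwise, it preserves $Q'$ and acts trivially on $D$. In particular it permutes the $\Psi_i$. The kernels of the actions of $\Gamma$ on the $\Psi_i$ are pairwise distinct by (\ref{code}). So if $w$ commutes with $\Gamma$, it preserves each $\Psi_i$.

On $\Psi_i$, the element $w$ commutes with a rotation of order $3$. It therefore acts as a power of this rotation times a sign, and it multiplies the $i$-th coordinate of $P'/Q'$ by that sign. As no coordinate vanishes on $D$, all the signs are $+1$. Hence $w$ is the image of $\gamma(c)$ for some $c\in\FF_3^n$. Since $w$ fixes $d$, equation (\ref{commutator}) gives $c\in C$. Finally $\gamma(c)^{-1}h$ is the identity on the Cartan subalgebra, so it lies in the adjoint torus $T(\Omega)$.
\end{proof}

\subsection{Norm groups and a twisted torus}

By (\ref{code}) and the definition of the $a_i$, we have a homomorphism
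\[
\rho:\Gal(\overline{K}/K)\to\Gamma,\qquad \rho(\sigma)=\gamma\big(\chi_{a_1}(\sigma),\ldots,\chi_{a_n}(\sigma)\big).
\]
The field $K(\sqrt[3]{a_1},\sqrt[3]{a_2})$ has degree $9$ over $K$. So $\rho$ is surjective, and it stays surjective over every finite extension of $K$ of degree prime to $3$.

\begin{lemma}\label{torus}
Let $E\supseteq K$ be a field and $\lambda_1,\ldots,\lambda_n\in E^*$. Define $\varepsilon:\Gal(\overline{E}/E)\to Z$ by $\varepsilon(\sigma)=\iota\big(\omega^{\chi_{\lambda_1}(\sigma)},\ldots,\omega^{\chi_{\lambda_n}(\sigma)}\big)$. The following are equivalent.
\begin{itemize}
\item[(i)] There is $y\in T(\overline{E})$ such that $\varepsilon(\sigma)\rho(\sigma)=y^{-1}\rho(\sigma)\,\sigma(y)$ for all $\sigma$.
\item[(ii)] There are $\alpha,\beta\in E^*$ such that
\[
\lambda_1\in\alpha N_1(E),\quad \lambda_2\in\beta N_2(E),\quad \lambda_3\in\alpha\beta^{-1}N_3(E),\quad \lambda_4\in\alpha\beta N_4(E).
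\]
\end{itemize}
They imply that $\lambda_1\lambda_2^{-1}\lambda_3^{-1}\in N_1(E)N_2(E)N_3(E)$.
\end{lemma}

\begin{proof}
Twisting by $\rho$ gives an exact sequence $1\to C\to\tilde{T}_\rho\to T_\rho\to1$. Here $\tilde{T}_\rho$ is the product of the norm one tori of the extensions $K(\sqrt[3]{a_i})/K$ for $i\leq n$. Thus $\HH^1(E,\tilde{T}_\rho)=\prod E^*/N_i(E)$, and the map to this group from $\HH^1(E,\mu_3^n)=(E^*/E^{*3})^n$ is the natural one.

Condition (i) says that $\varepsilon$ is a coboundary in $T_\rho$. Equivalently, the class of $(\lambda_i)$ in $\prod E^*/N_i(E)$ comes from $\HH^1(E,C)$. By (\ref{code}), the image of $\HH^1(E,C)$ consists of the classes of the tuples $(\alpha,\beta,\alpha\beta^{-1},\alpha\beta)$. This gives the equivalence. The last assertion follows from the first three conditions in (ii).
\end{proof}

\subsection{The cocycles $\xi_q$}

Let
\[
\Sigma=\{q\in k^*\ :\ q(1-q)\text{ is a cube in }k\}.
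\]
Note that $1\in\Sigma$. Put $f_1=g_1=1$, and for the other $q\in\Sigma$ put
\[
f_q=1-\frac{x}{q},\qquad g_q=1-\frac{1-x}{1-q}=\frac{x-q}{1-q}.
\]
If $q\neq1$, then $f_q/g_q=(q-1)/q=-q\cdot q(1-q)/q^3$. So for every $q\in\Sigma$,
\begin{equation}\label{ratio}
f_q/g_q\in q\,k^{*3}.
\end{equation}

Let $F=K(t_1,\ldots,t_r)$. Let $e_1,\ldots,e_r$ be the basis $d,z_1$ of $A$ if $n=3$, and the basis $d,z_1,z_2$ if $n=4$. Define
\[
\varepsilon_q(\sigma)=z_1^{\chi_{f_q}(\sigma)}z_2^{\chi_{g_q}(\sigma)},\qquad \tau(\sigma)=\prod_{j=1}^r e_j^{\chi_{t_j}(\sigma)},\qquad \xi_q=\tau\,\varepsilon_q\,\rho .
\]
Then $\xi_q$ is a homomorphism from $\Gal(\overline{F}/F)$ to $A\times\Gamma\subseteq G(k)$, and hence a cocycle with values in $G$. We denote its class by $\xi_q$ as well, and the twist of $G$ by $\xi_q$ by $G_q$.

\section{Distinguishing the groups $G_q$}\label{noniso}

The cocycle $\varepsilon_q\rho$ is defined over $K$ and commutes with $A$. So $A$ acts on the $K$-form $\g^q$ of $\s$ given by this cocycle. We grade $\g^q$ by letting $\g^q_m$ be the subspace on which each $e_j$ acts by $\omega^{-m_j}$. For $X\in\g^q_m$, the element $X\otimes t^{m/3}$ is fixed by the Galois action twisted by $\xi_q$. Comparing dimensions, we get
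\[
\Lie(G_q)=\LL(\g^q).
\]

\begin{lemma}\label{anisotropic}
The graded Lie algebra $\g^q$ satisfies $(\ast)$.
\end{lemma}

\begin{proof}
Let $K'/K$ have degree prime to $3$, and suppose that $X\in\g^q_m\otimes_K K'$ is non-zero and $\ad$-nilpotent. By the Jacobson--Morozov theorem, there is $Y\in\g^q\otimes_K K'$ such that $h=[X,Y]$ satisfies $[h,X]=2X$. Replacing $Y$ by its component of degree $-m$, we may assume that $h$ has degree $0$. By Morozov's lemma, $h$ and $X$ then belong to an $\mathfrak{sl}_2$-triple (for both results see \cite{Bo}, VIII, \S 11). So $h\neq0$ and the eigenvalues of $\ad h$ are integers.

By Lemma \ref{centralizer}(a), $h$ lies in $\Lie(T)\otimes_k\overline{K}$. All roots take integer values on it, so it is the differential of a non-trivial cocharacter of $T$. In particular it is fixed by the untwisted Galois action. It is also fixed by the action of $\Gal(\overline{K}/K')$ twisted by $\varepsilon_q\rho$. Now $Z$ acts trivially on $\Lie(T)$ and $\rho$ is surjective over $K'$. So $\Gamma$ fixes the cocharacter, which contradicts Lemma \ref{centralizer}(b).
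\end{proof}

\begin{proposition}\label{distinct}
Let $q,q'\in\Sigma$. If $G_q$ and $G_{q'}$ become isomorphic over a finite extension of $F$ of degree prime to $3$, then $q'/q\in k^{*3}$.
\end{proposition}

\begin{proof}
The Lie algebras of the two groups become isomorphic over the same extension. By Lemmata \ref{loop} and \ref{anisotropic}, $\g^q$ and $\g^{q'}$ become isomorphic as graded Lie algebras over some $K'/K$ of degree prime to $3$. Hence there is $h\in\Aut(\s\otimes_k\overline{K})$, commuting with $A$, such that
\[
\varepsilon_{q'}(\sigma)\rho(\sigma)=h^{-1}\,\varepsilon_q(\sigma)\rho(\sigma)\,\sigma(h)\qquad\text{for all }\sigma\in\Gal(\overline{K}/K').
\]
By Lemma \ref{centralizer}(c), $h$ normalizes $T$. Project the equation to $\Aut(\Phi)$, on which the Galois action is trivial. As $\rho$ is surjective over $K'$, the image of $h$ commutes with that of $\Gamma$. So $h=\gamma y$ with $\gamma\in\Gamma$ and $y\in T(\overline{K})$, by the same lemma.

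The element $\gamma$ is Galois invariant and commutes with $\varepsilon_q(\sigma)\rho(\sigma)$, while $y$ commutes with $\varepsilon_q(\sigma)$. The equation thus becomes
\[
\varepsilon_q(\sigma)^{-1}\varepsilon_{q'}(\sigma)\,\rho(\sigma)=y^{-1}\rho(\sigma)\,\sigma(y).
\]
This is condition (i) of Lemma \ref{torus} for $E=K'$ and $(\lambda_i)=(f_{q'}/f_q,\ g_{q'}/g_q,\ 1,\ 1)$. That lemma and (\ref{ratio}) give $q'/q\in N_1(K')N_2(K')N_3(K')$. Lemma \ref{multinorm} finishes the proof.
\end{proof}

\section{Comparing the invariants}\label{invariants}

\begin{proposition}\label{same}
Every cohomological invariant of $G$ takes the same value on all the classes $\xi_q$, $q\in\Sigma$.
\end{proposition}

\begin{proof}
Let $q\neq1$. We apply Lemma \ref{faddeev} to $\xi_q$ and $\xi_1$, with $E=k(t_1,\ldots,t_r)$ and $F=E(x)$. Let $P$ be a closed point of $\mathbb{A}^1_E$ and let $F_P$ be the completion of $F$ there. A unit of $F_P$ is congruent to its residue modulo cubes.

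Suppose that $P$ is none of the points $0$, $1$, $q$. Then the $a_i$, the $t_j$, $f_q$ and $g_q$ are units at $P$. So the characters which define $\xi_q$ and $\xi_1$ come from $E(P)$, and (ii) of Lemma \ref{faddeev} holds.

At the three remaining points, we check condition (ii) of Lemma \ref{torus} over $F_P$ for $(\lambda_i)=(f_q,g_q,1,1)$.
\begin{itemize}
\item[$x=0$:] Here $f_q$ and $a_2$ have residue $1$, so they are cubes. Take $\alpha=\beta=1$.
\item[$x=1$:] Here $g_q$ and $a_1$ have residue $1$, so they are cubes. Take $\alpha=\beta=1$.
\item[$x=q$:] Take $\alpha=f_q$ and $\beta=g_q$. The first two conditions are clear. The element $\beta/\alpha=-q/(1-q)$ is congruent to $a_3$ modulo cubes, so it lies in $N_3(F_P)$. Finally $a_4$ has residue $q(1-q)$, so it is a cube and $N_4(F_P)=F_P^*$.
\end{itemize}
In each case we obtain $y\in T(\overline{F_P})$ with $\varepsilon_q(\sigma)\rho(\sigma)=y^{-1}\rho(\sigma)\sigma(y)$. Since $\tau$ takes values in $T$, it follows that $\xi_q(\sigma)=y^{-1}\xi_1(\sigma)\sigma(y)$. Thus (i) of Lemma \ref{faddeev} holds at these points.
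\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Let $k_1=k_0(\omega)(q_1,q_2,\ldots)$, where the $q_i$ are independent variables. Let $k$ be obtained from $k_1$ by adjoining a cube root of each $q_i(1-q_i)$. Then $q_i\in\Sigma$ for all $i$.

By Kummer theory, an element of $k_1^*$ which is a cube in $k$ is congruent modulo $k_1^{*3}$ to a finite product $\prod_l\big(q_l(1-q_l)\big)^{m_l}$. Suppose that this holds for $q_i/q_j$ with $i\neq j$. The valuations at the $1-q_l$ show that $3$ divides every $m_l$. So $q_i/q_j$ is a cube in $k_1$, which is absurd.

An invariant of $G$ over $k_0$ restricts to one over $k$. Propositions \ref{distinct} and \ref{same} now show that the classes $\xi_{q_i}$ have the required properties.
\end{proof}

For the example over a rational function field, take $k=\QQ(\omega)$ and $q=-\omega$. Then $q(1-q)=1$, and $q$ is not a cube because $k$ has no primitive ninth root of unity. So $\xi_1$ and $\xi_{-\omega}$ have the same invariants, while $G_1$ and $G_{-\omega}$ are not isomorphic over any finite extension of $\QQ(\omega)(x,t_1,\ldots,t_r)$ of degree prime to $3$.

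The construction needs $\dim C=2$. For the subgroups of type $2A_2$ in $F_4$ and $2A_4$ in $E_8$ the corresponding kernel is cyclic. So our method says nothing about Serre's original question for $F_4$, nor about $E_8$ at the prime $5$.

\section{The Rost invariant in type $E_6$}

We use two properties of the Rost invariant $r$, which takes values in $\HH^3(-,\QQ/\ZZ(2))$. The first concerns a homomorphism from a product of absolutely almost simple simply connected groups to such a group. The pull-back of $r$ is the sum of the Rost invariants of the factors, each multiplied by its Dynkin index (\cite{GMS}, Part II, \S\S 7 and 9). The second concerns a central simple algebra $B$. The Rost invariant of the $\SL_1(B)$-torsor given by a scalar $\lambda$ is $\pm(\lambda)\cup[B]$, where the sign depends only on conventions (\cite{GQ}).

\begin{lemma}\label{fiveterm}
For $q\in\Sigma$ we have $(a_1,f_q)+(a_2,g_q)=0$.
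\end{lemma}

\begin{proof}
We may assume that $q\neq1$. The Steinberg relation gives $(x/q,f_q)=0$ and $((1-x)/(1-q),g_q)=0$. As $q(1-q)$ is a cube, the sum equals
\[
(q,f_q)+(1-q,g_q)=(q,f_q/g_q).
\]
By (\ref{ratio}) this is $(q,q)=(q,-1)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rostthm}]
Let $n=3$, and take $k$ and the $q_i$ as in the proof of Theorem \ref{mainthm}. Let $\tilde{G}_1$ be the simply connected cover of $G_1$. Lift $\iota$ to the simply connected cover of $G$ and twist by $\xi_1$. We get a homomorphism
\[
\SL_1(B_1)\times\SL_1(B_2)\times\SL_1(B_3)\to\tilde{G}_1,
\]
where $B_i$ is the twist of the algebra of $3\times3$ matrices by $\sigma\mapsto\mathrm{Int}\big(\delta^{\chi_{t_1}(\sigma)}\pi^{\chi_{a_i}(\sigma)}\big)$. Thus $[B_i]=\pm(a_i,t_1)$, with the same sign for all $i$. Each factor has Dynkin index $1$, since its coroots are coroots of $E_6$.

For $q\in\Sigma$, let $\theta_q\in\HH^1(F,\tilde{G}_1)$ be the image of the class $(f_q,g_q,1)\in\HH^1(F,\mu_3^3)$, where $\mu_3^3$ is the center of the product above. The image of this cocycle in $G_1$ is $\varepsilon_q$. So the twist of $\tilde{G}_1$ by $\theta_q$ is the simply connected cover of $G_q$. By the two properties of $r$ and Lemma \ref{fiveterm},
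\[
r(\theta_q)=\pm\big((a_1,f_q)+(a_2,g_q)\big)\cup(t_1)=0.
\]
An isomorphism of simply connected groups induces one of their adjoint quotients. Hence Proposition \ref{distinct} shows that the classes $\theta_{q_i}$ have the required properties.
\end{proof}

\end{document}
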